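\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\bz}{\mathbf z}
\begin{document}

\begin{center}
\textbf{CLOSED STEINER NETWORKS ON OVALOIDS AND IN RIEMANNIAN MANIFOLDS}\\
Claude. Autonomous unpublished manuscript
\end{center}
\vspace{.3cm}
\begin{center}ABSTRACT\end{center}
We prove that every closed Riemannian manifold of dimension at least three, and every ovaloid, supports closed immersed Steiner networks (trivalent geodesic graphs with all angles $2\pi/3$), with vertices as dense as one likes. No pinching, symmetry or genericity is assumed. For a generic metric in dimension at least three the networks are embedded; on a generic ovaloid they are embedded apart from transversal double points.
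\vspace{.6cm}

\textbf{0. Introduction.}

Closed geodesics exist in every closed Riemannian manifold. The next simplest critical points of length, and the steady states of the motion of networks by curvature, are those with triple junctions. By a \emph{closed Steiner network} in $M$ we mean a map from a finite trivalent graph into $M$ which takes each edge to a geodesic segment of positive length, the three segments at each vertex meeting at angles $2\pi/3$. The graph may be disconnected, and may have loops or multiple edges. As with closed geodesics, the map is not required to be injective unless we say that the network is \emph{embedded}. All metrics are smooth.

Existence is not a formality. In \cite{Freire} one finds strictly convex planar domains supporting no triode with free boundary, and the question whether some ovaloid (a closed surface of positive curvature) supports no embedded Steiner network at all. Variational methods run into the difficulty that edges shrink to points. Minimization succeeds on surfaces of positive genus \cite{IPT}, \cite{MNPR}, and the embedded networks of the round sphere are classified \cite{Heppes}. On an ovaloid, \cite{HM} obtain a net with three faces, which may however be a figure-eight geodesic. They get a theta graph if the metric is close to the round one, and \cite{Sciaraffia} extends this to nearly round spheres of all dimensions. In a general manifold, min-max methods produce stationary nets with no control on valence or multiplicity, and these may be unions of closed geodesics \cite{NR}, \cite{LS}. This led \cite{NP} to ask whether every closed manifold carries a stationary net, with multiplicities and of any valence, containing no closed geodesic. For generic metrics in dimension at least three, \cite{Talipov} shows that the stationary nets which are not unions of closed geodesics are dense, again with no restriction on valence.

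Our main result gives trivalent networks for every metric. Call a network \emph{essential} if, counted with multiplicity, it is not a sum of closed geodesics.

\textbf{Theorem 0.1.} \emph{Let $M$ be a closed Riemannian manifold of dimension $n\geq 3$, or a closed surface of positive curvature. For every $\epsilon>0$, $M$ supports an essential closed Steiner network whose vertices are $\epsilon$-dense. In particular, $M$ supports infinitely many geometrically distinct connected closed Steiner networks.}

\textbf{Theorem 0.2.} \emph{For a Baire-generic metric on a closed manifold of dimension $n\geq3$, the networks of Theorem 0.1 may be taken embedded. For a generic metric of positive curvature on a closed surface, they may be taken embedded except for transversal double points.}

\textbf{Corollary 0.3.} \emph{Every $M$ as in Theorem 0.1 carries a nonempty stationary geodesic net with integer multiplicities whose image contains no closed geodesic.}

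The corollary answers the question of \cite{NP} for these manifolds. Theorem 0.1 answers the question of \cite{Freire} when edges are allowed to cross. We do not settle that question for embedded networks on ovaloids. Crossings cannot be removed from our statement: by Gauss--Bonnet, an embedded Steiner network on an ovaloid has at most twelve faces.

The proof is a direct construction. Its building block is a variant of the `hexagonal chain' of \cite{Freire}: a polygonal path which winds many times around a tiny regular hexagon, with a radial leg at each corner. We call this tree a \emph{hub}. Being a tree, it exists in any metric. To first order its legs move independently, except that they share $n-1$ parameters and obey $n-1$ balance conditions (\emph{section 1}). We spread a great many hubs over the frame bundle and pair up their legs so that paired legs almost lie on the same geodesic. The problem is to close all the gaps exactly.

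In the limit of infinitely many hubs, the linearized problem is an integral equation on the frame bundle. If most edges are short, it is a small perturbation of the equation of a random walk, and is Fredholm (\emph{section 2}). The pairing can be chosen so that its kernel comes only from Killing fields (\emph{section 3}). In \emph{section 4} we use expanders to build graphs of bounded degree which inherit the linear estimates, with constants independent of the number of hubs. In \emph{section 5} we close the gaps, and the Killing fields are dealt with by a conservation law, as is customary in gluing constructions (cf.\ \cite{Kapouleas}). \emph{Section 6} treats generic metrics. The discretization borrows two ideas: the approximation of measure-preserving maps by permutations \cite{Lax}, and the zig-zag product of graphs \cite{RVW}.
\vspace{.4cm}

\textbf{1. Frames, hubs and links.}

\emph{1.1 Generalities.} We may assume $M$ is connected.

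Suppose first that $M$ is flat, and let $\Gamma$ be the lattice of all translations in its deck group. There is a non-obtuse triangle meeting $\Gamma$ exactly in its vertices. Joining them to the Fermat point gives a Steiner network in $\R^n/\Gamma$ with two distinct vertices. Finitely many generic translates of it project to a network in $M$ with $\epsilon$-dense, pairwise distinct vertices. This network is essential, since its density at a vertex is not an integer.

In sections 1--5 we therefore assume $M$ is \emph{not flat}. Networks project under coverings, so we also assume $M$ is oriented; the effect of this on essentiality is checked in 5.3.

Let $F$ be the bundle of positive orthonormal frames $x=(e_1,\dots,e_n)$, with its invariant probability measure $m$, and let $D=\dim F$. The connection identifies each tangent space of $F$ with $\R^n\times\mathfrak{so}(n)$. Write $\gamma_x$ for the geodesic with initial velocity $e_1$, $\varphi_t$ for parallel transport along it, and $K(x)$ for the sectional curvature of the plane $e_1\wedge e_2$. The group
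$$G=\R\times SO(n-1)$$
acts on $F$ on the right by $x\cdot(t,a)=(\varphi_tx)a$, where $a$ fixes $e_1$. We call $t$ the \emph{length} of $(t,a)$. Let $R\in SO(n)$ be the rotation by $\pi/3$ in the first two coordinates. Both $G$ and $R$ preserve $m$.

Let $\cJ_x$ be the space of normal Jacobi fields along $\gamma_x$; thus $\cJ_{xg}=\cJ_x$ for $g\in G$. We use the following coordinates on it, each with values in $\R^{n-1}$:
$$\begin{array}{rcl}
\alpha_x(J)&=&(\langle J',e_2\rangle,\langle J,e_3\rangle,\dots,\langle J,e_n\rangle),\\
\beta_x(J)&=&(-\langle J,e_2\rangle,\langle J',e_3\rangle,\dots,\langle J',e_n\rangle).
\end{array}$$
Vectors in $\R^{n-1}$ are split accordingly as $\zeta=(\zeta_2,\zeta_\perp)$. The Wronskian is
$$\omega(I,J)=\langle I,J'\rangle-\langle I',J\rangle=\alpha_x(I)\cdot\beta_x(J)-\beta_x(I)\cdot\alpha_x(J).\eqno(1.1)$$
The frame $xR^3$ belongs to the reversed geodesic, and $\alpha_{xR^3}=\alpha_x$, $\beta_{xR^3}=-\beta_x$.

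Let $v=(\tau,\Xi)$ be in the Lie algebra of $G$, and put $\Omega=(\Xi_{32},\dots,\Xi_{n2})$. If $J$ is fixed and $x$ moves in the direction $v$, the Jacobi equation and (1.1) give
$$\partial_v\alpha=A\alpha+H\beta,\quad \partial_v\beta=A'\alpha-A^T\beta,\quad
H=H(x,v)=\begin{pmatrix}\tau K(x)&\Omega^T\\ \Omega&\tau I\end{pmatrix}.\eqno(1.2)$$
The matrices $A,A'$ are smooth in $x$ and linear in $v$; their form will not matter. For $\tau=1$ we have $\det H=K-|\Omega|^2$. \emph{We fix $v_0=(1,\Xi_0)$ such that $H(x,v_0)$ is invertible for all $x$.} If $n\geq3$ it suffices to take $|\Omega_0|^2>\max K$. If $n=2$, then $H(x,v_0)=K>0$. Note that $H(xR,v_0)=H(x,v_0)$.

\emph{1.2 Hubs.} Fix $k\geq1$. Given $\bz=(y_0,g_0,\dots,g_{6k-2})\in F\times G^{6k-1}$, define
$$y_{i+1}=y_iR^2g_iR^{-1}.$$
At the base point of $y_i$, the first vectors of $y_i$, $y_iR^2$, $y_iR^4$ make angles $2\pi/3$. If all $g_i$ have positive length, the second of these directions leads to the base point of $y_{i+1}$, and the third leads back to that of $y_{i-1}$. We obtain an immersed Steiner tree, the \emph{hub} $\bz$. It has $6k$ \emph{radial legs}, with frames $y_i$, an \emph{entry leg} with frame $y_0R^4$, and an \emph{exit leg} with frame $y_{6k-1}R^2$. The leg frames are defined, and smooth, for all $\bz$.

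The \emph{regular hub} of size $s$ at $x$ is $\bz^s(x)=(\varphi_sx,(s,1),\dots,(s,1))$. Let $u_j,u_j^*$ be the first two columns of $R^j$. Since $u_i+u_{i+2}=u_{i+1}$, for the regular hub
$$y_i=\varphi_s(xR^i)+O(s^2).\eqno(1.3)$$
Put $\Psi_s(x)=(\varphi_sx)R$. Carrying the recursion one step further, we see that the entry and exit frames are, respectively,
$$\Psi_s(x)R^3\qquad\mbox{and}\qquad\varphi_{-s}\Psi_s(x)+O(s^2).\eqno(1.4)$$

A variation of $\bz$ induces a Jacobi field along each leg $\ell$. Let $(\alpha_\ell,\beta_\ell)$ be its coordinates in the frame of that leg.

\textbf{Lemma 1.1.} \emph{At the collapsed hub $\bz^0(x)$, the linear map $\dot\bz\mapsto(\alpha_\ell,\beta_\ell)_\ell$ does not depend on $x$. Its image consists of the families in which all $\alpha_\ell$ are equal and $\sum_\ell\beta_\ell=0$.}

\emph{Proof.} A variation $(\xi,B)\in\R^n\times\mathfrak{so}(n)$ of a frame $y$ induces along $\gamma_{yR^j}$ the field with coordinates
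$$\alpha=(B_{21},\xi_\perp),\qquad \beta_j=(-\xi\cdot u_j^*,(Bu_j)_\perp),$$
where $\perp$ denotes components $3,\dots,n$. So $\alpha$ is independent of $j$, and $\beta_0+\beta_2+\beta_4=0$. Moreover $\alpha,\beta_0,\beta_2$ can be prescribed freely. At the two ends of an edge of length zero the values of $\alpha$ agree and those of $\beta$ are opposite. This shows the conditions are necessary.

Conversely, given such a family, define $\beta$ on the inner edges successively so that the sum at each vertex vanishes, and choose a variation of each $y_i$ realizing these values. The variations of $y_iR^2$ and $y_{i+1}R$ then induce the same Jacobi field. Hence they differ by a vector tangent to the $G$-orbit, which we take as $\dot g_i$. \hfill$\square$

\emph{1.3 Links.} A \emph{link} is a pair $(x,w)\in F\times G$; it starts at $x$ and ends at $y=xw$. It is \emph{admissible} if $w$ has positive length and $(\alpha_x,\alpha_y):\cJ_x\to\R^{n-1}\times\R^{n-1}$ is an isomorphism. This is an open condition. Through this isomorphism,
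$$q_{x,w}(I,J)=\alpha_y(I)\cdot\beta_y(J)-\alpha_x(I)\cdot\beta_x(J)$$
becomes a bilinear form on $\R^{n-1}\times\R^{n-1}$. It is symmetric by (1.1).

Suppose $v=(1,\Xi)$ and $H(x,v)$ is invertible. For $y=x\exp(tv)$, (1.2) gives
$$\alpha_y=\alpha_x+t(A\alpha_x+H\beta_x)+O(t^2)|J|,\qquad\beta_y=\beta_x+O(t)|J|.\eqno(1.5)$$
So the link is admissible for small $t>0$, and both $tH\beta_x$ and $tH\beta_y$ equal
$$\alpha_y-\alpha_x+O(t)(|\alpha_x|+|\alpha_y|),\eqno(1.6)$$
locally uniformly in $(x,v)$.

Call $w$ \emph{universal} if $(x,w)$ is admissible for every $x$. For example, $\exp(tv_0)$ is universal for small $t>0$. \emph{Every $w$ of positive length is a product of universal elements.} This is clear if $n=2$. If $n\geq3$, write $w=\exp t(1,\Xi)$, and choose $\Xi_1$ so large that both $\Xi\pm\Xi_1$ satisfy $|\Omega|^2>\max K$. For small $\epsilon>0$,
$$\exp2\epsilon(1,\Xi)=\exp\epsilon(1,\Xi+\Xi_1)\cdot\exp\epsilon(1,\Xi-\Xi_1+O(\epsilon))$$
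is a product of two universal elements, and $w$ is a power of such a product.
\vspace{.4cm}

\textbf{2. The averaged problem.}

\emph{2.1 Rules.} The statistics of a pairing of legs are described by a measure on links.

\emph{Definition 2.1.} A \emph{rule} is a probability measure $\mu$ on $F\times G$ whose images under $(x,w)\mapsto x$ and $(x,w)\mapsto xw$ are both $m$. We require it to be a finite sum of measures $\rho(x)\,dm(x)\,d\nu(w)$, with $\rho$ smooth and ${\rm supp}\,\rho\times{\rm supp}\,\nu$ a compact set of admissible links.

Let $\cH$ be the Hilbert space of $L^2$ maps $\psi:F\to\R^{n-1}$ with $\psi(xR)=\psi(x)$. One should think of $\psi(x)$ as the common value of $\alpha$ at a hub placed at $x$. Define a bounded self-adjoint operator $L_\mu$ on $\cH$ by
$$\langle L_\mu\psi,\chi\rangle=\int q_{x,w}\big((\psi(x),\psi(xw)),(\chi(x),\chi(xw))\big)\,d\mu.$$
It is an average of multiplications by smooth matrices, composed with the identity or with the diffeomorphisms $\Phi_{j,w}^{\pm1}$, where
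$$\Phi_{j,w}(x)=xR^jwR^{-j},\qquad j\in\Z/6.$$
Hence it is bounded on each Sobolev space $\cH^r=\cH\cap H^r$.

A Killing field $X$ restricts to a Jacobi field on each geodesic. Let $X^\perp$ be its normal part, and put $\psi_X(x)=\alpha_x(X^\perp)$. These functions form a finite-dimensional space $\cK\subset\cH$. Since the two marginals of $\mu$ agree,
$$\langle L_\mu\psi_X,\chi\rangle=\int\big(\chi(xw)\cdot\beta_{xw}(X^\perp)-\chi(x)\cdot\beta_x(X^\perp)\big)\,d\mu=0.$$
Thus $\cK\subset\ker L_\mu$ for every rule.

\emph{2.2 Short links.} Throughout, $C_n$ denotes constants depending only on $n$. Let $\delta>0$ be a small number, which will also depend only on $n$. Put $\Lambda(x)=t_0H(x,v_0)$, $w_0=\exp(t_0v_0)$ and $W=w_0V$, where $V$ is a ball about the identity for a bi-invariant metric on $G$. By (1.6), we may fix $t_0$ and then $V$ so small that, for all $w\in\overline W$, all links $(x,w)$ are admissible and
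$$|\Lambda(x)\beta_x-(\alpha_y-\alpha_x)|+|\Lambda(y)\beta_y-(\alpha_y-\alpha_x)|\leq\delta(|\alpha_x|+|\alpha_y|).\eqno(2.1)$$
We also arrange that $|d\Phi_{j,w}^{\pm1}-I|\leq\delta$ for these $w$.

Let $\mu_0$ be the product of $m$ and normalized Haar measure on $W$. Let $Pf$ be the mean of $f\circ\Phi_{j,w}^{\pm1}$ over $j$, $w\in W$ and both signs. Put
$$\cE(f)=2\langle f,f-Pf\rangle=\mathop{\rm mean}_{j,w}\|f\circ\Phi_{j,w}-f\|_2^2.$$
It is important that the constant in the next lemma does not depend on $W$.

\textbf{Lemma 2.2.} \emph{There is an operator $S$ with smooth kernel such that, for all $f\in L^2(F)$,}
$$\|f\|_2^2\leq C_n\cE(f)+2\|Sf\|_2^2.$$

\emph{Proof.} Fix $j$. The operators $T_gf=f\circ\Phi_{j,g}$ form a unitary representation of $G$. Let $V'$ be the ball with half the radius of $V$. For $g\in V'$ and $w\in w_0V'$,
$$\|T_gf-f\|=\|T_{wg}f-T_wf\|\leq\|T_{wg}f-f\|+\|T_wf-f\|.$$
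Both $w$ and $wg$ lie in $W$, and $|V|\leq C_n|V'|$. Averaging over $w$ gives
$$\|f\circ\Phi_{j,g}-f\|^2\leq C_n\cE(f)\qquad(g\in V').\eqno(2.2)$$

Let $Y_a$ and $Y_b'$ be bases of the vector fields generating the actions $\Phi_0$ and $\Phi_1$. Together with the brackets $[Y_a,Y'_b]$, they span $TF$ everywhere. Indeed, they already span the horizontal fields in the directions $e_1,e_2$, and all coordinate rotations except $e_1\wedge e_2$. If $n=2$, the bracket of the horizontal fields is a nonzero multiple of the missing rotation, because $K\neq0$. If $n\geq3$, that rotation is a multiple of $[u_0^*\wedge e_3,u_1^*\wedge e_3]$. For $b\geq3$, the horizontal field in the direction $e_b$ is a multiple of the bracket of $u_0^*\wedge e_b$ with the horizontal field in the direction $u_1$.

By compactness, for a small $\tau>0$ the fields $Y_a$, $Y_b'$ and $(\exp\tau Y_b')_*Y_a$ span $TF$ everywhere. List them as $Z_1,\dots,Z_l$, where $l\leq C_n$. Put
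$$Sf=\int f\circ\exp(t_1Z_1)\circ\dots\circ\exp(t_lZ_l)\,\rho(t)\,dt,$$
with $\rho$ a smooth probability density supported near $0\in\R^l$. For each $x$ the composition is a submersion in $t$, so $S$ has a smooth kernel. The composition is also a product of at most $3l$ maps as in (2.2). Hence $\|f-Sf\|^2\leq C_n\cE(f)$. \hfill$\square$

\emph{2.3 Mixtures.} Let $r=D+4$, so that $H^r\subset C^3$. For a rule $\mu$, let $c(\mu)$ be the sum of $\sup|\Lambda|\cdot\sup_{{\rm supp}\,\mu}|q_{x,w}|$ and the norm of $\Lambda L_\mu$ on $\cH^r$. A \emph{mixture} is a finite sum $\sum_{i\geq0}\lambda_i\mu_i$, where $\mu_0$ is as above, the $\mu_i$ are rules, the $\lambda_i$ are positive rationals, and
$$\lambda_0=1,\qquad\sum_{i\geq1}\lambda_ic(\mu_i)<\delta.\eqno(2.3)$$
Its operator is $L=\sum\lambda_iL_{\mu_i}$.

\textbf{Proposition 2.3.} \emph{If $\delta$ is small, the operator of a mixture is Fredholm on $\cH$, and its kernel consists of $C^3$ functions.}

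\emph{Proof.} By (2.1), $\Lambda L_{\mu_0}\psi$ is twice the mean of $B\psi-B'(\psi\circ\Phi_{j,w}^{\pm1})$, where $B,B'$ are smooth matrices within $C_n\delta$ of the identity. Differentiate $r$ times along the parallelization of $F$. Using $|d\Phi_{j,w}^{\pm1}-I|\leq\delta$ and (2.3), we obtain
$$\langle\Lambda L\psi,\psi\rangle_{H^r}\geq\cE(\nabla^r\psi)-C_n\delta\|\psi\|_{H^r}^2-C\|\psi\|_{H^{r-1}}\|\psi\|_{H^r}.$$
Likewise $\langle\Lambda L\psi,\psi\rangle\geq\cE(\psi)-C_n\delta\|\psi\|^2$. By Lemma 2.2, $\Lambda L$ is the sum of a coercive and a compact operator, both on $\cH$ and on $\cH^r$. So $L$ is Fredholm of index zero on both spaces.

The range $L\cH^r$ is $L^2$-orthogonal to the kernel of $L$ in $\cH$. Its codimension in $\cH^r$ is therefore at least the dimension of that kernel. Hence the kernels in $\cH$ and $\cH^r$ coincide. \hfill$\square$
\vspace{.4cm}

\textbf{3. Removing the kernel.}

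\textbf{Proposition 3.1.} \emph{There is a mixture whose operator has kernel exactly $\cK$.}

The proof occupies this section. Choose a mixture for which $\dim\ker L$ is least, and let $\psi\in\ker L$. Then
$$\langle L_\mu\psi,\psi\rangle=0\quad\mbox{for every rule }\mu.\eqno(3.1)$$
Indeed, for small rational $\lambda>0$, $L+\lambda L_\mu$ is the operator of a mixture. Its kernel is isomorphic to that of its Schur complement on $\ker L$. This complement is $\lambda$ times the compression of $L_\mu$, plus $O(\lambda^2)$, and by minimality it must vanish.

For an admissible link, let $J_{x,w}$ be the Jacobi field with $\alpha_x=\psi(x)$ and $\alpha_{xw}=\psi(xw)$. Put $Q(x,w)=q_{x,w}(J_{x,w},J_{x,w})$. We shall deduce from (3.1) that all the $J_{x,w}$ come from one Killing field.

\emph{3.1 Exchanging partners.}

\textbf{Lemma 3.2.} \emph{If $(x,w)$ and $(x,w')$ are admissible, then for $g\in G$ near the identity}
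$$Q(xg,g^{-1}w)-Q(x,w)=Q(xg,g^{-1}w')-Q(x,w').$$

\emph{Proof.} Put $w_\epsilon=\exp(\epsilon v_0)$. We first show that, for small $\epsilon>0$, some rule dominates a positive multiple of $m\times\delta_{ww_\epsilon}$ near $x$.

Write $w=w_1\cdots w_l$ with all $w_i$ universal, and start from the measure $\sum_im\times\delta_{w_i}$. Let $\rho:F\to[0,1]$ be a bump function with small support, equal to $1$ near $x$. For each $z$, with weight $\rho(z)\,dm(z)$, remove the $l$ consecutive links leading from $z$ to $zw$. In their place insert the link $(z,w)$ and the trivial links $(zw_1\cdots w_i,1)$, $0<i<l$. The measure stays nonnegative and its marginals do not change. Now divide by $l$, and replace every link $(z,g)$ by $(z,gw_\epsilon)$. For small $\epsilon$ all links are then admissible, and we have the desired rule.

Fix $g$ so that the four links in the statement are admissible. Apply the construction to $(x,w)$ and to $(xg,g^{-1}w')$, and average the two rules. For $z$ near $x$, with an arbitrary small smooth weight, replace the pair of links
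$$(z,ww_\epsilon),\ (zg,g^{-1}w'w_\epsilon)\qquad\mbox{by}\qquad(z,w'w_\epsilon),\ (zg,g^{-1}ww_\epsilon).$$
The result is again a rule. Subtracting the two instances of (3.1), we see that the sum of $Q$ over the first pair equals the sum over the second. Now let $\epsilon\to0$. \hfill$\square$

We differentiate this identity at $g=1$ in a direction $v$. Put $y=xw$, $J=J_{x,w}$, $\beta=\beta_x(J)$, and let $\dot J$ be the derivative of $J_{xg,g^{-1}w}$. Define
$$l(v)=\partial_v\psi(x)-A(x,v)\psi(x).$$
We have $\alpha_y(\dot J)=0$ and, by (1.2), $\alpha_x(\dot J)=l(v)-H\beta$. Evaluating $\omega(J,\dot J)$ at both ends gives
$$\psi(y)\cdot\beta_y(\dot J)-\psi(x)\cdot\beta_x(\dot J)=-\beta\cdot\alpha_x(\dot J).$$
By (1.2) again, the derivative of $Q$ is
$$-\beta\cdot\alpha_x(\dot J)-\partial_v\psi\cdot\beta-\psi\cdot(A'\psi-A^T\beta)=\beta\cdot H\beta-2\beta\cdot l(v)-\psi\cdot A'\psi.$$
Let ${\cal B}_x$ be the closure of the set of all $\beta_x(J_{x,w})$, with $(x,w)$ admissible. We have shown that
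$$\beta\cdot H(x,v)\beta-2\beta\cdot l(v)\quad\mbox{is constant on }{\cal B}_x,\mbox{ for each }v.\eqno(3.2)$$
Moreover, letting $t\to0$ in (1.5),
$$H(x,v)^{-1}l(v)\in{\cal B}_x\quad\mbox{if }v=(1,\Xi)\mbox{ and }H(x,v)\mbox{ is invertible}.\eqno(3.3)$$

\emph{3.2 One Jacobi field on each geodesic.} Let $J^x\in\cJ_x$ be the field with $\alpha_x=\psi(x)$ and $\beta_x=H(x,v_0)^{-1}l(v_0)$. It depends continuously on $x$.

\textbf{Lemma 3.3.} \emph{$J^{xg}=J^x$ for all $x\in F$ and $g\in G$.}

\emph{Proof.} (i) \emph{If $K(x)\neq0$, then ${\cal B}_x$ is a single point.} We drop $x$ from the notation. First note that
$$\zeta\cdot H(v)\zeta=0\ \mbox{ for all }v\quad\Longrightarrow\quad\zeta=0,\eqno(3.4)$$
since the hypothesis says that $K\zeta_2^2+|\zeta_\perp|^2=0$ and $\zeta_2\zeta_\perp=0$.

By (3.3), $b=H(1,0)^{-1}l(1,0)$ lies in $\cal B$. The linear function $l(v)-H(v)b$ depends only on $\Xi$; call it $l'(\Xi)$. By (3.2), every $\zeta\in{\cal B}-b$ satisfies
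$$\zeta\cdot H(\tau,\Xi)\zeta=2\zeta\cdot l'(\Xi)\quad\mbox{for all }(\tau,\Xi).\eqno(3.5)$$
In view of (3.4), it suffices to show that $l'=0$.

For small $\Xi$, (3.3) lets us apply (3.5) to $\zeta=H(1,\Xi)^{-1}l'(\Xi)$. We get $\zeta\cdot H(1,0)\zeta=0$ and $\zeta\cdot H(1,\Xi)\zeta=0$, that is,
$$K\zeta_2^2+|\zeta_\perp|^2=0,\qquad\zeta_2\,(\Omega\cdot\zeta_\perp)=0.$$
Taking lowest-order terms in $\Xi$, the same equations hold for the linear map $\bar\zeta(\Xi)=H(1,0)^{-1}l'(\Xi)$. If $\bar\zeta\not\equiv0$, the first equation gives $\bar\zeta_2\not\equiv0$ and $\bar\zeta_\perp=\bar\zeta_2\,c$ for a fixed vector $c\neq0$. The second then says that a product of nonzero linear forms vanishes identically, which is absurd. So $l'=0$.

(ii) \emph{If $K(x)\neq0$, then}
$$\psi(xw)=\alpha_{xw}(J^x)\quad\mbox{for all }w\mbox{ of positive length}.\eqno(3.6)$$
If $(x,w)$ is admissible, (i) and (3.3) give $J_{x,w}=J^x$, as required. By continuity it is enough to show that, for any $y=xw$, the link from $xg$ to $y$ is admissible for some $g$ arbitrarily close to $1$.

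Suppose not. Then $\ker\alpha_{xg}\cap\ker\alpha_y$ has constant positive dimension on an open set of $g$ where $K(xg)\neq0$. Take a smooth nonzero local section $J$, and put $\beta=\beta_{xg}(J)$. Differentiating $\alpha_{xg}(J)=0$ gives $\alpha_{xg}(\partial_vJ)=-H\beta$. Both $J$ and $\partial_vJ$ lie in $\ker\alpha_y$, so
$$0=\omega(J,\partial_vJ)=\beta\cdot H(xg,v)\beta\quad\mbox{for all }v.$$
By (3.4), $J=0$, a contradiction.

(iii) The set $O$ of frames satisfying (3.6) is closed. Let $x\in O$ and let $w$ have positive length. Differentiating (3.6) at $xw$ in the direction $v_0$ gives $J^{xw}=J^x$, so $xw\in O$. The lemma will follow once we show that $O=F$.

If $y\notin O$, then by (ii) $K(yw^{-1})=0$ for all $w$ of positive length. As the complement of $O$ is open, there is an open cone in some $T_pM$ along whose geodesic rays the Jacobi equation is $J''=0$. On this cone $\exp_p$ is a local isometry. The cone contains a Euclidean ball of radius greater than the diameter of $M$, and the image of such a ball is all of $M$. So $M$ is flat, contrary to our assumption. \hfill$\square$

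\emph{3.3 The Killing field.} By Lemma 3.3, each oriented geodesic carries a Jacobi field $J$ such that $\psi=\alpha(J)$ at all its frames. We now use $\psi(xR)=\psi(x)$ to show that these fields are the normal parts of one vector field $X$.

Let $n\geq3$ and $p\in M$. For a unit vector $u$ at $p$, let $J_u$ be the value at $p$ of the field on the geodesic with velocity $u$. Consider the line $\ell_u=J_u+\R u$ in $T_pM$. If $u,u'$ make an angle $\pi/3$, the invariance of $\psi_\perp$ says that $J_u-J_{u'}$ lies in the plane of $u,u'$. So $\ell_u$ meets $\ell_{u'}$. Three unit vectors at mutual angles $\pi/3$ are linearly independent, so their lines are concurrent.

Thus, for fixed $u$, the point $\ell_u\cap\ell_{u'}$ is a continuous function on the $(n-2)$-sphere of possible $u'$. It takes equal values at any two points at angular distance $\arccos(1/3)$ on that sphere. This angle is an irrational multiple of $\pi$, so the function is a constant $X_u$. Then $X_u=X_{u'}$, and so $X_u=X(p)$ is independent of $u$. The field $X$ is $C^3$, since $\langle X,e_3\rangle$ is a component of $\psi$.

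Let $n=2$, and let $Y_u$ be the horizontal field in the direction $u\in\R^2$. The Jacobi equation gives $\langle J,e_2\rangle=-K^{-1}Y_{u_0}\psi$. Hence
$$Y_u(K^{-1}Y_u\psi)=-(u\cdot u)\psi$$
for $u=u_0$, and by invariance for $u_1$ and $u_2$. Both sides are quadratic in $u$, so the identity holds for all $u\in\mathbb C^2$.

Expand $\psi=\sum\psi_j$ in Fourier series along the fibres; only $j\in6\Z$ occur. Functions of weight $j>0$ are differentials of order $j$ on $M$. For one of the null vectors $u=(1,\pm i)$, the operator $Y_u$ lowers the weight by one and acts as $\bar\partial$ on these differentials (see \cite{GK}). It is injective on each positive weight, since the sphere has no holomorphic differentials. Applying this twice gives $\psi_j=0$ for $j\geq2$. As $\psi$ is real, it is a function on $M$. We let $X$ be $-K^{-1}\nabla\psi$ rotated by $\pi/2$.

In both cases $\langle\nabla_{e_1}X,e_2\rangle$ is the first component of $\psi$, so it is invariant under $R$. The contribution to it of the symmetric part of $\nabla X$ is a second harmonic in the angle of rotation, and must therefore vanish. So $X$ is conformal. With $f=\frac1n{\rm div}X$, a conformal field satisfies along any geodesic
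$$X''+{\rm Rm}(X,\dot\gamma)\dot\gamma=2f'\dot\gamma-\nabla f.$$
The normal part of the left side vanishes, so $f$ is constant. Since $\int f=0$, $X$ is a Killing field and $\psi=\psi_X$. This proves Proposition 3.1. \hfill$\square$
\vspace{.4cm}

\textbf{4. The graph.}

Fix a mixture $\sum\lambda_i\mu_i$ as in Proposition 3.1, and let $\Pi$ be the orthogonal projection onto $\cK$. Then $L+\Pi$ is invertible. Two more parameters will be chosen: first a small $\theta>0$, then a large multiple $N$ of $6$. We put
$$\eta=N^{-1/D},\qquad s=\eta^{1/2}.$$
The symbol $o(1)$ refers to $N\to\infty$. Constants $C$ never depend on $N$, and in this section they do not depend on $\theta$.

\emph{4.1 Cells and darts.} A compact connected Riemannian manifold of dimension $D$ can be partitioned, for all large $N$, into $N$ measurable sets of equal volume and diameter at most $CN^{-1/D}$ \cite{GL}. Apply this to $F/\langle R\rangle$ and lift. We get $6N$ \emph{cells} in $F$, of equal measure and diameter at most $C\eta$, freely permuted by $R$. Choose a point in each cell, equivariantly.

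A \emph{dart} $d$ is a pair consisting of a cell and an element of $(\Z/N)^2$; let $x_d$ be the chosen point of its cell. There will be one hub for each of the $N^3$ orbits of $R$ on darts. In each hub $h$ choose a \emph{root} dart, in such a way that all cells contain equally many roots. Let $x_h$ be the point of the root.

Functions on hubs are regarded as invariant functions on darts, and their $L^p$ norms refer to normalized counting measure. Let $E$ denote averaging over $(\Z/N)^2$. We identify its range with the invariant step functions on $F$. For functions on $F$, $E$ denotes averaging over cells.

By \cite{GG} (see also \cite{HLW}, Theorem 8.2), there are eight permutations of $(\Z/N)^2$ whose average has norm at most $5\sqrt2/8$ on functions of mean zero. Taking all words of a fixed length, we get permutations $\vartheta_1,\dots,\vartheta_\kappa$ of the darts which preserve cells and commute with $R$. Their average $\bar\vartheta f=\kappa^{-1}\sum_af\circ\vartheta_a$ satisfies
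$$\|\bar\vartheta-E\|_{L^2\to L^2}\leq\theta.\eqno(4.1)$$
Here $\kappa$ is independent of $N$, and we may assume $\kappa\geq1/\theta$.

\textbf{Lemma 4.1.} \emph{For each $i$ there is a permutation $\sigma_i$ of the darts, and for each dart $d$ a link $l_i(d)\in{\rm supp}\,\mu_i$ from the cell of $d$ to the cell of $\sigma_id$, such that, uniformly for invariant step functions,}
$$\mathop{\rm mean}_d\,q_{l_i(d)}\big((\psi(d),\psi(\sigma_id)),(\chi(d),\chi(\sigma_id))\big)=\langle L_{\mu_i}\psi,\chi\rangle+o(1)\|\psi\|_2\|\chi\|_2,$$
$$\mathop{\rm mean}_d|f(d)-f(\sigma_0d)|^2=\cE(f)+o(1)\|f\|_2^2.$$

\emph{Proof.} The matrix $6N\mu_i\{x\in c,\ xw\in c'\}$, indexed by pairs of cells, is doubly stochastic. By the Birkhoff--von Neumann theorem it is the mean of a random permutation $\sigma$. For each cell $c$, pick a link from $c$ to $\sigma c$ according to the conditional law of $\mu_i$. Do this independently for each element of $(\Z/N)^2$.

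Each form on the left is then an average of $N^2$ independent random forms, whose expectation is the main term on the right. These forms have bounded norm, on a space of dimension at most $nN$. So the expected square of the Hilbert--Schmidt norm of the error is at most $C/N$, and some outcome makes all the errors $o(1)$. \hfill$\square$

\emph{4.2 Edges.} Let $k_0$ be a common denominator of the $\lambda_i$. Put $\lambda=\sum\lambda_i$ and $k=2k_0\lambda\kappa^2$. Each hub will wind $k$ times, so it has $k$ radial legs in each of its six directions. Note that $k$ does not depend on $N$.

For each $i$, each dart $d$ and each $a,b\leq\kappa$, introduce $k_0\lambda_i$ \emph{ordinary edges} from the dart $\vartheta_ad$ to the dart $\vartheta_b\sigma_id$. Their \emph{model} is the link $l_i(d)$. An edge leaving a dart $d'$ uses a radial leg in the direction of $x_{d'}$. An edge arriving at $d'$ uses one in the opposite direction $x_{d'}R^3$. Exactly $k/2$ edges leave, and $k/2$ arrive at, each dart. So we can use every radial leg exactly once.

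It remains to pair the exit and entry legs. We choose sizes $s_h\in[s/2,3s/2]$ and a permutation $h\mapsto h^+$ of the hubs such that
$${\rm dist}\big(\Psi_{s_h}(x_h)w_0,\ \Psi_{s_{h^+}}(x_{h^+})\big)\leq C\eta.\eqno(4.2)$$
This is possible with all $s_h=s$. Indeed, let $\Phi$ be a diffeomorphism of $F$ preserving $m$. The Birkhoff--von Neumann theorem gives a permutation $\sigma$ of the cells with $\Phi(c)\cap\sigma c\neq\emptyset$. The roots are equally distributed among the cells, so there is a permutation of the hubs which moves each $x_h$ to within $C\eta$ of $\Phi(x_h)$. Here $C$ depends only on the Lipschitz constant of $\Phi$. Apply this to $\Phi(x)=\Psi_s^{-1}(\Psi_s(x)w_0)$.

A \emph{special edge} joins the exit leg of $h$ to the entry leg of $h^+$. Its model is $(\Psi_{s_h}(x_h),w_0)$. The special edges are what keep the hubs from collapsing.

\emph{4.3 The linear estimate.} For an edge $e$, write $h,h'$ for its initial and final hubs, $x,y$ for the ends of its model, and $q_e$ for the form of its model. Define an operator $\hat L$ on $\R^{n-1}$-valued functions on hubs by
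$$\langle\hat L\psi,\chi\rangle=\frac1{6k_0\kappa^2N^3}\sum_eq_e\big((\psi(h),\psi(h')),(\chi(h),\chi(h'))\big).$$

\textbf{Proposition 4.2.} \emph{If $\theta$ is small and $N$ is large, $\hat L+E\Pi E$ is invertible, and its inverse has norm at most $C\eta^{-1/4}$ on $L^\infty$.}

\emph{Proof.} Let $\hat P$ be the operator of the simple random walk on hubs along the ordinary edges with $i=0$, taken in both directions. Put $\hat\cE(f)=2\langle f,f-\hat Pf\rangle$, and let $\Lambda$ act at $h$ by $\Lambda(x_h)$. We begin with three observations.

(a) \emph{On every $L^p$, the operator $\Lambda\hat L-2(I-\hat P)$ has norm at most $C_n\delta$.} It suffices to bound its row and column sums. For edges with $i=0$ use (2.1), and for those with $i\geq1$ use (2.3). The special edges contribute $O(\kappa^{-2})$. Replacing $\Lambda(x_h)$ by its value at the end of a model costs $o(1)$.

(b) $\|f\|_2^2\leq C_n\hat\cE(f)+C_n\|SEf\|_2^2$. Indeed, by (4.1) and Lemma 4.1,
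$$\hat\cE(f)=2\|f\|_2^2-2\langle\bar\vartheta f,(\bar\vartheta f)\circ\sigma_0\rangle\geq2\|f-Ef\|_2^2+\cE(Ef)-(4\theta+o(1))\|f\|_2^2.$$
Now apply Lemma 2.2 to $Ef$.

(c) $\|E\hat L\psi-ELE\psi\|_2\leq(C\theta+o(1))\|\psi\|_2$. To see this, pair with a step function $\chi$, which is invariant under the $\vartheta_a$. Averaging over $a,b$ replaces $\psi$ by $\bar\vartheta\psi$ in the sum over ordinary edges. Then use (4.1) and Lemma 4.1. The special edges again contribute $O(\kappa^{-2})$.

Let $f=(\hat L+E\Pi E)\psi$. If $\delta$ is small, (a) and (b) give
$$\|\psi\|_2\leq C\big(\|f\|_2+\|SE\psi\|_2+\|\Pi E\psi\|_2\big).$$
Let $B$ be $S$ or $\Pi$, and put $B'=B(L+\Pi)^{-1}$. Since $B'$ is compact and the projections $E$ converge strongly to $I$, we have $\|B'(I-E)\|\to0$. By (c),
$$\|BE\psi\|_2\leq\|B'E(L+\Pi)E\psi\|_2+o(1)\|\psi\|_2\leq C\|f\|_2+(C\theta+o(1))\|\psi\|_2.$$
For small $\theta$ we conclude that $\|\psi\|_2\leq C\|f\|_2$. In particular the operator is invertible.

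Now let $p=12D$, and let $\phi$ be a component of $\psi$. We use the elementary inequality (of Stroock and Varopoulos)
$$(|a|^{p/2}-|b|^{p/2})^2\leq\frac{p^2}{4(p-1)}(a-b)(|a|^{p-2}a-|b|^{p-2}b).$$
It gives $\hat\cE(|\phi|^{p/2})\leq C_n\|(I-\hat P)\phi\|_p\|\phi\|_p^{p-1}$. Apply (b) to $|\phi|^{p/2}$, and recall that $S$ maps $L^1$ to $L^2$. We obtain
$$\|\psi\|_p\leq C_n\|(I-\hat P)\psi\|_p+C\|\psi\|_{p/2}.$$
By (a), if $\delta$ is small in terms of $n$, this yields $\|\psi\|_p\leq C\|f\|_p+C\|\psi\|_{p/2}$. Interpolating the last norm between $L^2$ and $L^p$, we get $\|\psi\|_p\leq C\|f\|_p$. Finally, there are $N^3$ hubs, so
$$\|\psi\|_\infty\leq N^{3/p}\|\psi\|_p\leq C\eta^{-1/4}\|f\|_\infty.\eqno\square$$
\vspace{.2cm}

\textbf{5. Existence of closed networks.}

From now on $\theta$, and hence $k$, is fixed.

\emph{5.1 Closing the gaps.} Let $\bz^*$ be the family of regular hubs $\bz^{s_h}(x_h)$. We consider nearby families $\bz=(\bz_h)$, in the exponential coordinates given by the parallelization. All norms in this section are supremum norms, unless indicated.

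Let $e$ be an edge, with model of length $t$ from $x$ to $y$. Take a unit vector near $e_1(x)$, and follow its geodesic for a time near $0$ until it meets the hypersurface $\exp(e_1(x)^\perp)$. For a unit vector near $e_1(y)$, do the same for a time near $-t$. In normal coordinates, the position and the normal part of the velocity at that moment are the initial data of an element of $\cJ_x$. This gives a chart on the geodesics near the model. Its differential at the model assigns to a variation its Jacobi field.

In this chart, let $\cF_e(\bz)\in\cJ_x$ be the initial leg of $e$ minus the reversed final leg of $e$. If $\cF_e(\bz)=0$, the two legs are the ends of a single geodesic segment, of length close to $t$. The models lie in a fixed compact set and each $\cF_e$ involves at most two hubs. So $\cF=(\cF_e)$ has bounded second derivatives, uniformly in $N$. By (1.3), (1.4) and (4.2),
$$\|\cF(\bz^*)\|\leq C(\eta+s^2)\leq C\eta.\eqno(5.1)$$
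Moreover $d\cF(\bz^*)={\cal A}+O(s)$, where $\cal A$ is computed from the collapsed hubs as follows. Let $\ell,\ell'$ be the initial and final legs of $e$, with the data of Lemma 1.1. Then ${\cal A}_e\dot\bz=J_e^+-J_e^-$, where
$$(\alpha_x,\beta_x)(J_e^+)=(\alpha_\ell,\beta_\ell),\qquad(\alpha_y,\beta_y)(J_e^-)=(\alpha_{\ell'},-\beta_{\ell'}).$$

For $\chi\in\cK$, define $(\Theta\chi)_e\in\cJ_x$ by $(\alpha_x,\beta_x)=(0,E\chi(h))$ on ordinary edges, and as zero on special edges.

\textbf{Lemma 5.1.} \emph{The map $(\dot\bz,\chi)\mapsto{\cal A}\dot\bz-\Theta\chi$ has a right inverse $\cal G$ of norm at most $C\eta^{-1/4}$.}

\emph{Proof.} Let $f=(f_e)$ be given. For a function $\psi$ on hubs, define $J_e$ by
$$\alpha_x(J_e)=\psi(h),\qquad\alpha_y(J_e)=\psi(h')+\alpha_y(f_e).$$
Put $J_e^+=J_e+(\Theta\chi)_e$ and $J_e^-=J_e-f_e$, so that $J_e^+-J_e^--(\Theta\chi)_e=f_e$. This assigns to each leg of a hub $h$ data with $\alpha_\ell=\psi(h)$. By the definition of $\hat L$, the sum of the $\beta_\ell$ at $h$ is
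$$6k_0\kappa^2\,(-\hat L\psi+\lambda E\chi+f')(h),$$
where $f'$ is linear in $f$ and $\|f'\|\leq C\|f\|$. The sum vanishes if we take
$$\psi=(\hat L+E\Pi E)^{-1}f',\qquad\chi=-\lambda^{-1}\Pi E\psi.$$
Lemma 1.1 then provides $\dot\bz$, and Proposition 4.2 gives the bound. \hfill$\square$

We now solve $\cF(\bz)=\Theta\chi$ in the form $(\bz-\bz^*,\chi)={\cal G}f$. The equation reads
$$f=-\cF(\bz^*)-\big[\cF(\bz)-\cF(\bz^*)-{\cal A}(\bz-\bz^*)\big].$$
Consider the ball in $f$ whose radius is twice the bound (5.1). On it, the right side has Lipschitz constant at most $C(s+\eta^{3/4})\eta^{-1/4}=o(1)$. The contraction principle gives a solution, with
$$\|\bz-\bz^*\|\leq C\eta^{3/4}=o(s).\eqno(5.2)$$
In particular, all inner edges of all hubs have positive length.

\emph{5.2 The conservation law.} We claim that $\chi=0$. Write $\chi=\psi_X$, where $X$ is a Killing field with $\|X\|_{C^2}\leq C\|\chi\|_2$. The quantity $I_X(\gamma)=\langle X,\dot\gamma\rangle$ is constant along geodesics and changes sign under reversal. Its sum over the three directions at a vertex is zero, and hence so is its sum over the legs of a hub. Therefore
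$$\sum_e\big[I_X(\mbox{initial leg of }e)-I_X(\mbox{reversed final leg of }e)\big]=0.$$
The differential of $I_X$ at the model is $\omega(X^\perp,\cdot)$. In the chart, both legs are $o(1)$, and they differ by $(\Theta\chi)_e$. So special edges contribute zero, and by (1.1) an ordinary edge contributes
$$\chi(x)\cdot E\chi(h)+o(1)\|\chi\|_2^2.$$
The mean of these terms is $(1+o(1))\|\chi\|_2^2$. Thus $\chi=0$ for large $N$.

We have shown that $\cF(\bz)=0$. The hubs, with the segments joining their legs, form a closed Steiner network. By (1.3) and (5.2) its vertices are $Cs$-dense.

\emph{5.3 Essential networks.} It is conceivable that each vertex of this network coincides with another one having the opposite three directions. We rule this out by a suitable choice of the sizes $s_h$.

For a smooth odd function $f$ on the unit tangent bundle, let ${\cal T}(f)$ be the sum of the values of $f$ on the three outgoing directions at all vertices. Then $-{\cal T}(f)$ is the integral, over the network, of the derivative of $f$ along the geodesic flow. That derivative is even, so $\cal T$ depends only on the image with its multiplicities. It vanishes for a sum of closed geodesics.

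Fix a unit vector $u_*$ and let $c=1/100$. Let $U$ be the set of hubs $h$ with $e_1(x_h)$ within $cs$ of $u_*$. Since $\eta=o(s)$, we have $|U|\geq C^{-1}s^{2n-1}N^3$. As in 4.2, choose a permutation $h\mapsto\tilde h$ with $x_{\tilde h}$ within $C\eta$ of $\varphi_{s/2}x_h$. It moves $U$ off itself. For $h\in U$ put
$$s_h=3s/2,\qquad s_{\tilde h}=s/2,$$
and give all other hubs size $s$. Up to $O(\eta)$, this just exchanges the frames $\Psi_s(x_h)$ and $\Psi_s(x_{\tilde h})$. So (4.2) holds once we conjugate the permutation $h\mapsto h^+$ by these exchanges, and 5.1--5.2 produce a network.

Let $u_{**}$ be the image of $-u_*$ under the geodesic flow for time $3s/2$. Take a bump function $b\geq0$ with Lipschitz constant $O(1/s)$, equal to $1$ within $2cs$ of $u_{**}$ and supported within $3cs$. Put $f(u)=b(u)-b(-u)$. Only $O(s^{2n-1}N^3)$ hubs contribute to ${\cal T}(f)$. By (1.3) and (5.2),
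$${\cal T}(f)=k\sum_h\sum_{i=0}^5\sum_{j=0}^2f\big(e_1(\varphi_{s_h}(x_hR^i)R^{2j})\big)+o(s^{2n-1}N^3).$$
Suppose first that all $s_h$ in this formula are replaced by $s$. The maps $x\mapsto\varphi_s(xR^i)R^{2j}$ preserve $m$, so each sum over $h$ is $N^3$ times a Riemann sum for $\int f=0$. It is therefore $o(s^{2n-1}N^3)$.

Now consider the hubs whose size was changed. In normal coordinates at the base point of $u_*$, their old hexagons have radius $s$, and centres near $0$ and $\frac s2u_*$. The new ones have radii $3s/2$ and $s/2$, respectively. The only corners near $-\frac{3s}2u_*$ are the new ones with $h\in U$ and $i=3$, and each of these contributes $1$. Hence
$${\cal T}(f)=k|U|+o(s^{2n-1}N^3)>0.$$
If $M$ was replaced by its orientation cover, add to $b$ its image under the deck transformation. The second bump is far from the changed hubs, so the same estimate holds, and $f$ descends to the original manifold. This completes the proof of Theorem 0.1. \hfill$\square$

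\emph{Proof of Corollary 0.3.} The image of an essential network is a finite geodesic graph with integer multiplicities, balanced at each vertex. If it contains a closed geodesic, lower the multiplicities along the underlying prime geodesic by one. The result is still balanced and essential, hence nonempty. The process stops after finitely many steps. \hfill$\square$
\vspace{.4cm}

\textbf{6. Generic metrics.}

Theorem 0.2 follows by applying the next proposition to the networks of Theorem 0.1. The images, taken with multiplicity one, have points of valence three and so are essential.

\textbf{Proposition 6.1.} \emph{For a generic smooth metric on a closed $n$-manifold, the image of every closed Steiner network is a geodesic graph whose vertices are triple junctions with angles $2\pi/3$ or, only if $n=2$, transversal crossings of two arcs.}

\emph{Proof.} Call a point a \emph{node} if it is the image of a vertex, or if two edges pass through it with different tangent lines. There are finitely many nodes, say $a$. The rest of the image consists of $b$ disjoint embedded open geodesic arcs joining nodes. Each direction of an arc at a node belongs to a triple of such directions with sum zero, or to an antipodal pair.

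Regard these relations as conditions on the tuple of directions at the node. A triple imposes $n$ independent conditions. Any further direction makes a prescribed angle with some other direction, which is at least one more condition. If there is no triple there are at least two pairs, and each imposes $n-1$ conditions. So at every node the tuple lies in a submanifold of codimension at least $n$. At a node not of the stated kinds, it lies in one of codimension at least $n+1$. Only countably many combinatorial types occur; fix one with a node of this last sort.

Configurations of this type are described by the positions of the nodes and the initial velocities of the arcs, parametrized on $[0,1]$. These are $na+nb$ parameters. They must satisfy $nb$ conditions for the arcs to end at the right nodes, and at least $na+1$ conditions on the directions.

The conditions become transversal if we also vary the metric. Indeed, the nodes, initial directions and lengths are free parameters. Consider a conformal change whose logarithm $f$ vanishes on one arc and is supported near an interior point of it. It changes that arc by a solution of the Jacobi equation with right side proportional to $\nabla^\perp f$. This right side can be any normal field supported near the point. So the terminal unit vectors of the arcs can be varied arbitrarily and independently, using a finite-dimensional family of metrics.

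Transversality persists for nearby metrics and for a compact neighbourhood of the configuration. There are more conditions than parameters. By Sard's theorem, the nearby metrics admitting a solution in this neighbourhood form a relatively closed, nowhere dense set. Countably many such neighbourhoods cover all pairs of a metric and a configuration of the given type. Hence the exceptional metrics form a meagre set. \hfill$\square$

\emph{Remark 6.1.} For $n\geq3$ we do not know whether embedded networks exist for every metric; the correction (5.2) is too large to exclude accidental intersections. For $n=2$ the construction needs the curvature to have no zeros, since $H=K$ in (1.2). It does not apply to spheres whose curvature changes sign.

\end{document}
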